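\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\bK}{\mathbf K}\newcommand{\bF}{\mathbf F}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}
\title[Topological graphs and operators on Banach spaces]
{Topological graphs and the $K$-theory of the algebra of operators on a Banach space}
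\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every pair of abelian groups, with any distinguished element in the first, is the $K$-theory of the algebra of bounded operators on a Banach space. The space can be taken of the form $C(K)$, where $K$ is built from one of Katsura's graphs of circles. Countable groups are also realized by a separable space.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $\cB(Y)$ be the algebra of bounded operators on a complex Banach space $Y$. Its $K$-groups record how the finite powers of $Y$ decompose and how their automorphisms deform. They vanish for Hilbert space and for many other classical spaces. Gowers and Maurey \cite{GM} showed that they can be far from trivial, and used them to prove that one of their spaces is isomorphic to its cube but not to its square. This led to the following problem, studied by Laustsen \cite{L1,L2} and Zs\'ak \cite{Zs}.

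\medskip\noindent
{\bf Problem}. Which pairs of abelian groups occur as $\big(K_0(\cB(Y)),K_1(\cB(Y))\big)$?
\medskip

Laustsen \cite{L1} realized $(\Z^m,\Z^n)$ for all $m,n\ge0$, and Zs\'ak \cite{Zs} obtained $K_0\cong\mathbb Q$. Motakis \cite{Mo} proved that every separable commutative unital $C^*$-algebra is the Calkin algebra of a Banach space. This yields many more countable groups. However, in his examples $\cB(Y)$ has a character, so the identity generates an infinite cyclic direct summand of $K_0$. Among spaces of continuous functions, Kania, Koszmider and Laustsen \cite{KKL2} found the pair $(\Z,0)$ for $C[0,\omega_1]$. To our knowledge the problem has remained open, even for countable groups.

For simple $C^*$-algebras, Katsura \cite{Ka4} gave a very concrete way to prescribe $K$-theory. He replaces the vertices and edges of a directed graph by circles, and labels each edge by the degrees of its two attaching maps. One of the two resulting matrices governs $K_0$, and the other governs $K_1$. We use this idea to solve the problem. What matters for us is that Katsura's model consists of local homeomorphisms of a space. These act on continuous functions as naturally as they act on Hilbert space.

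An \'etale groupoid $\cG$ with compact unit space $L$ generates a Banach algebra $\cA(\cG)$ of weighted composition operators on $C(L)$ (Definition \ref{def:A}). Our first result makes this algebra a retract of some $\cB(C(K))$ without changing $K$-theory.

\medskip\noindent
{\bf Theorem A}. {\em Let $\cG$ be a Hausdorff \'etale groupoid with compact unit space, in which the units with trivial isotropy are dense. Then there are a compact Hausdorff space $K$ and an exact sequence
\[
0\longrightarrow\cJ\longrightarrow\cB(C(K))\longrightarrow\cA(\cG)\longrightarrow0
\]
of Banach algebras, split by a unital homomorphism, with $K_0(\cJ)=K_1(\cJ)=0$.}
\medskip

For a unital Banach algebra $A$ we write $\bK(A)=(K_0(A),[1],K_1(A))$. Applying Theorem A to graphs of circles gives the complete answer.

\medskip\noindent
{\bf Theorem B}. {\em Let $G_0,G_1$ be abelian groups, of any cardinality, and let $g\in G_0$. Then there is a compact Hausdorff space $K$ with $\bK\big(\cB(C(K))\big)\cong(G_0,g,G_1)$.}

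\medskip\noindent
{\bf Corollary C}. {\em For every integer $q\ge1$ there is a compact Hausdorff space $K$ such that, for $m,n\ge1$, the spaces $C(K)^m$ and $C(K)^n$ are isomorphic if and only if $m\equiv n\pmod q$.}
\medskip

Without the requirement that the space be a $C(K)$, Corollary C goes back to \cite{Go,GM}. All our proofs are in ZFC. The spaces $K$ are large, and they cannot in general be metrizable. Indeed, an infinite-dimensional separable $C(K)$ is isomorphic to its own $c_0$-sum, which forces both $K$-groups to vanish. If we leave the class of $C(K)$-spaces, countable groups can be realized separably. Let $\cW(Y)$ denote the ideal of weakly compact operators.

\medskip\noindent
{\bf Theorem D}. {\em For every separable unital Banach algebra $A$ there is a Banach space $Y$ with separable bidual such that $\cB(Y)/\cW(Y)\cong A$ and $\bK(\cB(Y))\cong\bK(A)$. In particular, every triple $(G_0,g,G_1)$ with $G_0,G_1$ countable is realized by a separable Banach space.}
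\medskip

We do not determine which uncountable groups are realized by separable spaces.

Several ingredients besides Katsura's construction have earlier sources. The homomorphism in Theorem A is modelled on the character of $\cB(C[0,\omega_1])$ found by Loy and Willis \cite{LW}, as described by means of club sets in \cite{KKL1}. Ladder systems with guessing properties were used to restrict operators by Koszmider and Zieli\'nski \cite{KZ}. Realizing a ring as an endomorphism ring modulo a small ideal is a classical theme in module theory \cite{CG}. Our computation of $K_*(\cA(\cG))$ follows the strategy of Phillips \cite{Ph} for the $L^p$ Cuntz algebras. Theorem D combines Bellenot's $J$-sums \cite{Be} with Read's use of incomparable James-type norms \cite{Rd}. In both constructions the kernel is treated as in Laustsen's work on James spaces \cite{L2}.

Section \ref{sec:pre} collects the tools. In Section \ref{sec:step} we construct a $C(K)$-space whose operators, modulo an ideal with zero $K$-theory, are those preserving a given algebra of test families. Section \ref{sec:gpd} chooses the test families for a groupoid and proves Theorem A. In Section \ref{sec:graph} we compute the $K$-theory of $\cA(\cG)$ for graphs of circles, and in Section \ref{sec:all} we prove Theorem B and Corollary C. Section \ref{sec:sep} contains the proof of Theorem D.

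\section{Preliminaries}\label{sec:pre}

We use topological $K$-theory of complex Banach algebras, including Bott periodicity and the six-term exact sequence \cite{Bl}. We also need the following known facts. For (i) see \cite{Bl}, for (ii) see the appendix of \cite{Bo}, and for (iii) see \cite{PS}.

\begin{proposition}\label{prop:K}
\begin{enumerate}
\item If a Banach algebra $A$ is the closure of a directed union of closed subalgebras $A_\lambda$, then $K_*(A)=\varinjlim K_*(A_\lambda)$.
\item Let $A'$ be a dense unital subalgebra of a unital Banach algebra $A$, complete in a finer algebra norm. If every matrix over $A'$ which is invertible over $A$ is invertible over $A'$, then $K_*(A')\to K_*(A)$ is an isomorphism.
\item The Pimsner--Voiculescu exact sequence holds, and is natural, for the crossed product $\ell^1(\Z,B)$ of a Banach algebra $B$ by an isometric automorphism. Hence an equivariant homomorphism $B\to B'$ which is an isomorphism on $K$-theory induces an isomorphism $K_*(\ell^1(\Z,B))\to K_*(\ell^1(\Z,B'))$.
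\end{enumerate}
\end{proposition}

The next lemma is essentially due to Laustsen \cite{L2}.

\begin{lemma}\label{lem:ideal}
Let $Y=X\oplus Z$, where $Z$ is isomorphic to $c_0(Z)$ or to $\ell_2(Z)$. Let $\cJ\subset\cB(Y)$ be the closure of the ideal of operators which factor through $Z$. Then $K_0(\cJ)=K_1(\cJ)=0$.
\end{lemma}

\begin{proof}
Infinite repetition defines an endomorphism $\rho$ of $\cB(Z)$ for which $\mathrm{id}\oplus\rho$ is conjugate to $\rho$. Thus $K_*(\cB(Z))=0$.

Let $P$ be the projection onto $Z$, so that $\cB(Z)=P\cJ P$. The products $UV$ with $U\in\cJ P$ and $V\in P\cJ$ are dense in $\cJ$. Let $\Omega$ be a point or $\R$. By density, every class in $K_1(C_0(\Omega,\cJ))$ is represented by an invertible matrix $1+ab$, where $a$ and $b$ are rectangular matrices over $C_0(\Omega,\cJ P)$ and $C_0(\Omega,P\cJ)$. The identity
\[
\begin{pmatrix}1&-a\\0&1\end{pmatrix}
\begin{pmatrix}1+ab&0\\0&1\end{pmatrix}
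\begin{pmatrix}1&0\\b&1\end{pmatrix}
=
\begin{pmatrix}1&0\\b&1\end{pmatrix}
\begin{pmatrix}1&0\\0&1+ba\end{pmatrix}
\begin{pmatrix}1&-a\\0&1\end{pmatrix}
\]
shows that $[1+ab]=[1+ba]$. The latter class comes from $K_1(C_0(\Omega,\cB(Z)))=0$. The two choices of $\Omega$ give the two assertions.
\end{proof}

A \emph{club} in a regular uncountable cardinal $\kappa$ is a closed unbounded subset, and a set is \emph{stationary} if it meets every club. A union of fewer than $\kappa$ non-stationary sets is non-stationary. Fodor's lemma says that a function $\alpha\mapsto\beta_\alpha<\alpha$ on a stationary set is constant on a stationary subset. We use Shelah's club guessing theorem, see \cite[Chapter III]{Sh} or \cite[Section 2]{AM}.

\begin{proposition}\label{prop:guess}
Let $\tau,\kappa$ be infinite regular cardinals with $\tau^+<\kappa$. For each $\delta<\kappa$ of cofinality $\tau$ one can choose a strictly increasing continuous sequence $(\delta_i)_{i<\tau}$ with supremum $\delta$, so that every club in $\kappa$ contains $\{\delta_i\mid i<\tau\}$ for some $\delta$.
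\end{proposition}

Let $\cG$ be a Hausdorff \'etale groupoid with domain and range maps $d,r$ and compact unit space $L$. Call $x\in L$ \emph{free} if its isotropy group is trivial, that is, if $d$ is injective on $r^{-1}(x)$. We assume that the free points are dense. For $f\in C_c(\cG)$ and $h\in C(L)$ put
\[
(T_fh)(x)=\sum_{r(\gamma)=x}f(\gamma)h(d(\gamma)),\qquad
\|f\|_r=\sup_{x\in L}\sum_{r(\gamma)=x}|f(\gamma)|.
\]
Then $T_{f*f'}=T_fT_{f'}$. The last sum is continuous in $x$, and equals $\|T_f^*\delta_x\|$ when $x$ is free. Hence $\|T_f\|=\|f\|_r$.

\begin{definition}\label{def:A}
We denote by $\cA(\cG)$ the norm closure of $\{T_f\mid f\in C_c(\cG)\}$ in $\cB(C(L))$.
\end{definition}

\section{Spaces of step functions}\label{sec:step}

Throughout this section we fix a non-empty compact Hausdorff space $L$, a non-empty set $I$, and a $C^*$-subalgebra $\cD\subset\ell_\infty(I,C(L))$ which contains the constant families. Operators on $C(L)$ act on families entrywise. We will realize the closed unital algebra
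\[
\Stab(\cD)=\{a\in\cB(C(L))\mid a\cD\subset\cD\}
\]
as a retract of some $\cB(C(K))$.

Choose a regular cardinal $\tau\ge|I|,|C(L)|$, and put $\kappa=(2^\tau)^+$. Let $S$ and $W$ be the sets of ordinals below $\kappa$ of cofinality $\tau$ and $\tau^+$, respectively. The set $W$ is stationary. Fix sequences $(\delta_i)_{i<\tau}$ for $\delta\in S$ as in Proposition \ref{prop:guess}, and a map $\iota\colon\tau\to I$ all of whose fibres are unbounded.

\begin{definition}\label{def:X}
Let $X$ be the space, with the supremum norm, of bounded functions $f\colon\kappa\to C(L)$ satisfying the following.
\begin{enumerate}
\item $f$ vanishes above some $\beta<\kappa$.
\item There is $P\subset\kappa$ with $|P|\le\tau$ such that $f(\alpha)$ depends only on $P\cap\alpha$.
\item For each $\delta\in S$ there is $\psi\in\cD$ such that, for all sufficiently large $i<\tau$, $f$ equals $\psi(\iota(i))$ on $(\delta_i,\delta_{i+1}]$.
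\end{enumerate}
For a club $\Gamma$, put $X_\Gamma=\{f\in X\mid f=0\text{ on }\Gamma\cap W\}$.
\end{definition}

In (iii) the family $\psi$ is unique, and $\|\psi\|\le\|f\|$. Since $\tau$ and $\kappa$ are regular and uncountable, the three conditions pass to uniform limits. So $X$ is a commutative $C^*$-algebra, and each $X_\Gamma$ is a closed ideal. The algebra $X$ contains $1_{[0,\gamma]}h$ for all $\gamma<\kappa$ and $h\in C(L)$. Moreover, $\Stab(\cD)$ acts pointwise on $X$ and on each $X_\Gamma$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item For $f\in X$ and $\alpha\in W$, the function $f$ is constant on $(\beta,\alpha]$ for some $\beta<\alpha$.
\item At most $2^\tau$ elements of $X$ vanish above a given $\beta<\kappa$.
\item Let $W'\subset W$ be stationary, and let $f_\alpha\in X$ satisfy $f_\alpha(\alpha)\ne0$ for $\alpha\in W'$. Then there are $\beta<\kappa$ and $h\neq0$ such that $f_\alpha(\beta)=h$ for stationarily many $\alpha\in W'$.
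\item For $\delta\in S$ and $\psi\in\cD$, let $f_{\delta,\psi}$ be equal to $\psi(\iota(i))$ on $(\delta_i,\delta_{i+1}]$ for each $i<\tau$, and to $0$ elsewhere. Then $f_{\delta,\psi}\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) holds because $P\cap\alpha$ is bounded in $\alpha$.

For (ii), we may take $P\subset[0,\beta]$. There are at most $(2^\tau)^\tau=2^\tau$ such sets. Each has at most $\tau$ initial segments, so it accounts for at most $\tau^\tau=2^\tau$ functions.

(iii) follows from (i), Fodor's lemma and $|C(L)|<\kappa$.

In (iv), take $P=\{\delta_i\mid i<\tau\}$. The third condition of Definition \ref{def:X} is clear at $\delta$. If $\delta'\in S\setminus\{\delta\}$, then $P\cap\delta'$ is bounded in $\delta'$. So $f_{\delta,\psi}$ is constant just below $\delta'$, and the condition holds at $\delta'$ as well.
\end{proof}

\begin{lemma}\label{lem:local}
Let $X'$ be $X$ or one of the ideals $X_\Gamma$, and let $T\colon X'\to X$ be an operator. Then there is a club $\Delta$ such that $f(\alpha)=0$ implies $(Tf)(\alpha)=0$, for all $f\in X'$ and $\alpha\in\Delta\cap W$.
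\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic} (ii), for each $\beta$ there is $b(\beta)<\kappa$ such that $Tf$ vanishes above $b(\beta)$ whenever $f$ vanishes above $\beta$. The ordinals $\alpha$ with $b(\beta)<\alpha$ for all $\beta<\alpha$ form a club $\Delta_0$.

Let $W'$ be the set of $\alpha\in W$ for which some $f_\alpha$ in the unit ball of $X'$ vanishes on $[0,\alpha]$ and has $(Tf_\alpha)(\alpha)\ne0$. Suppose that $W'$ is stationary. By Lemma \ref{lem:basic} (iii), there are $\beta$ and $h\ne0$ with $(Tf_\alpha)(\beta)=h$ for unboundedly many $\alpha$. For any $n$ we can choose $n$ of these $f_\alpha$ with disjoint supports. Their sum has norm at most $1$, and its image takes the value $nh$ at $\beta$. This is impossible for large $n$. So some club $\Delta\subset\Delta_0$ misses $W'$.

Now let $\alpha\in\Delta\cap W$ and $f(\alpha)=0$. Then $f=1_{[0,\beta]}f+1_{(\alpha,\kappa)}f$ for some $\beta<\alpha$. Both summands lie in $X'$, and both of their images vanish at $\alpha$.
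\end{proof}

\begin{lemma}\label{lem:phi}
For $T\in\cB(X)$ there is a unique $\phi(T)\in\cB(C(L))$ such that, for some club $\Gamma$,
\begin{equation}\label{eq:phi}
(Tf)(\alpha)=\phi(T)\big(f(\alpha)\big)\qquad(f\in X,\ \alpha\in\Gamma\cap W).
\end{equation}
The map $\phi$ is a contractive unital homomorphism onto $\Stab(\cD)$, split by the pointwise action.
\end{lemma}

\begin{proof}
Take $\Delta$ from Lemma \ref{lem:local}. For $\alpha\in\Delta\cap W$ define $a_\alpha h=T(1_{[0,\alpha]}h)(\alpha)$. Then $\|a_\alpha\|\le\|T\|$, and $(Tf)(\alpha)=a_\alpha(f(\alpha))$ for all $f\in X$. There are at most $2^\tau$ operators on $C(L)$, so $a_\alpha$ has a constant value $a$ on an unbounded set $U\subset\Delta\cap W$.

Let $\Gamma$ be the club of those limit points of $U$ which lie in $\Delta$. For $\alpha\in\Gamma\cap W$, the function $T(1_{[0,\alpha]}h)$ equals $ah$ on $U\cap\alpha$ and is constant near $\alpha$. Hence $a_\alpha=a$, which proves \eqref{eq:phi} with $\phi(T)=a$. Uniqueness, linearity and multiplicativity follow by intersecting clubs.

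It remains to show that $a\in\Stab(\cD)$. The limit points of $\Gamma\cap W$ form a club, so there is $\delta\in S$ such that every $\delta_i$ is one of them. Choose $\beta_i\in\Gamma\cap W\cap(\delta_i,\delta_{i+1}]$. For $\psi\in\cD$ we have
\[
(Tf_{\delta,\psi})(\beta_i)=a\big(\psi(\iota(i))\big)\qquad(i<\tau).
\]
Since $Tf_{\delta,\psi}\in X$, there is $\psi'\in\cD$ such that the left side equals $\psi'(\iota(i))$ for all large $i$. The fibres of $\iota$ are unbounded, so $a\psi=\psi'\in\cD$.
\end{proof}

By \eqref{eq:phi}, $\phi(T)=0$ if and only if the range of $T$ lies in some $X_\Gamma$. Let $Z$ be the $c_0$-sum of countably infinitely many copies of each $X_\Gamma$. Then $Z$ is a commutative $C^*$-algebra, and $Z\cong c_0(Z)$.

\begin{lemma}\label{lem:Z}
The range of every operator $U\colon Z\to X$ lies in some $X_\Gamma$.
\end{lemma}

\begin{proof}
Write $Z_t$ for the summands of $Z$. By Lemma \ref{lem:local}, for each $t$ there is a club $\Gamma_t$ with $U(Z_t)\subset X_{\Gamma_t}$. Suppose that the conclusion fails. Then for stationarily many $\alpha\in W$ there are $t_\alpha$ and $z_\alpha$ in the unit ball of $Z_{t_\alpha}$ with $(Uz_\alpha)(\alpha)\ne0$. By Lemma \ref{lem:basic} (iii), we may assume that $(Uz_\alpha)(\beta)=h$ for a fixed $\beta$ and a fixed $h\ne0$.

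A sum of $z_\alpha$'s from distinct summands has norm at most $1$, so only finitely many indices $t_\alpha$ occur. One of them, say $t$, occurs for stationarily many $\alpha$. Some such $\alpha$ lies in $\Gamma_t$, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:machine}
There are a compact Hausdorff space $K$ and a continuous surjective homomorphism $\Phi\colon\cB(C(K))\to\Stab(\cD)$, split by a unital homomorphism, with $K_*(\ker\Phi)=0$.
\end{proposition}

\begin{proof}
Put $Y=X\oplus Z$. Write operators on $Y$ as $2\times2$ matrices, and set $\Phi(T)=\phi(T_{11})$. By Lemma \ref{lem:Z}, $\phi$ annihilates every operator on $X$ which factors through $Z$. So $\Phi$ is multiplicative. It is split by the pointwise action of $\Stab(\cD)$ on all summands.

If $\Phi(T)=0$, then $T_{11}$ factors through some $X_\Gamma$, and hence through $Z$. The other three entries also factor through $Z$. Thus $\ker\Phi$ consists exactly of the operators which factor through $Z$, and Lemma \ref{lem:ideal} gives $K_*(\ker\Phi)=0$.

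Finally, $Y$ is a commutative $C^*$-algebra, so its unitization $Y\oplus\C$ is some $C(K)$. Since $Y$ contains a complemented copy of $c_0$, it is isomorphic to $Y\oplus\C$ as a Banach space.
\end{proof}

\section{Operators coming from a groupoid}\label{sec:gpd}

We now find test families which single out $\cA(\cG)$ among all operators on $C(L)$. Let $\cG$ be as in Theorem A, with unit space $L$. Put $I=C(L,[-1,1])$. For $f\in C_c(\cG)$ let $\hat f=(T_fh)_{h\in I}$. Let $\cD_\cG$ be the closed subalgebra of $\ell_\infty(I,C(L))$ generated by the constant families and the families $\hat f$. It is self-adjoint, because the functions in $I$ are real.

\begin{proposition}\label{prop:stab}
We have $\Stab(\cD_\cG)=\cA(\cG)$.
\end{proposition}

\begin{proof}
Let $f\in C_c(U)$ for an open bisection $U$, and take $\chi\in C_c(U)$ equal to $1$ on the support of $f$. Then
\[
T_f(h_1h_2\cdots h_n)=T_f(h_1)\,T_\chi(h_2)\cdots T_\chi(h_n)\qquad(h_i\in C(L)).
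\]
Since $T_f$ and $T_\chi$ send generators of $\cD_\cG$ to generators, $T_f$ preserves $\cD_\cG$. Such functions $f$ span $C_c(\cG)$, so $\cA(\cG)\subset\Stab(\cD_\cG)$.

Conversely, let $T\in\Stab(\cD_\cG)$. The family $(h)_{h\in I}$ is $\widehat{1_L}$, so $(Th)_{h\in I}\in\cD_\cG$. Given $\e>0$, there are therefore $f_1,\dots,f_n\in C_c(\cG)$ and a polynomial $P(x;t_1,\dots,t_n)$ with coefficients in $C(L)$ such that
\begin{equation}\label{eq:poly}
\big|Th(x)-P\big(x;T_{f_1}h(x),\dots,T_{f_n}h(x)\big)\big|\le\e\qquad(h\in I,\ x\in L).
\end{equation}
Let $Q\subset\cG$ be a compact set containing the supports of the $f_i$. For $x\in L$, consider the measure $m_x=T^*\delta_x$ and the finite set $Q_x=d(Q\cap r^{-1}(x))$. Taking $h=0$ in \eqref{eq:poly} gives $|P(x;0)|\le\e$. Hence $|m_x(h)|\le2\e$ for all $h\in I$ which vanish on $Q_x$, and so
\begin{equation}\label{eq:tail}
|m_x|(L\setminus Q_x)\le4\e .
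\end{equation}

For $\gamma\in\cG$ whose range $x$ is free, put $a(\gamma)=m_x(\{d(\gamma)\})$. Such elements $\gamma$ are dense in $\cG$, because $r$ is open. If $h\in I$ equals $1$ at $d(\gamma)$ and has sufficiently small support, then $T_{f_i}h(x)=f_i(\gamma)$ for all $i$. Shrinking the support of $h$ in \eqref{eq:poly}, we get
\[
\big|a(\gamma)-P\big(r(\gamma);f_1(\gamma),\dots,f_n(\gamma)\big)\big|\le\e .
\]
The second term is continuous on all of $\cG$, and $a$ does not depend on $\e$. Therefore $a$ extends to a continuous function on $\cG$.

Choose $\chi\in C_c(\cG)$ with $0\le\chi\le1$ and $\chi=1$ on $Q$, and put $f=\chi a$. For free $x$, the measure $T_f^*\delta_x$ is the product of $m_x$ with a $[0,1]$-valued function which equals $1$ on $Q_x$. By \eqref{eq:tail}, $\|m_x-T_f^*\delta_x\|\le4\e$. Since the free points are dense, $\|T-T_f\|\le4\e$. Thus $T\in\cA(\cG)$.
\end{proof}

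\begin{proof}[Proof of Theorem A]
Apply Proposition \ref{prop:machine} to $\cD_\cG$, and use Proposition \ref{prop:stab}.
\end{proof}

\section{Graphs of circles}\label{sec:graph}

In this section we attach a groupoid $\cG_E$ to a labelled graph $E$, and show that Katsura's formula for $K$-theory remains true for $\cA(\cG_E)$. No countability is assumed.

Let $E=(E^0,E^1,d,r)$ be a directed graph. A path is a sequence $\mu=e_1e_2\cdots$ of edges with $d(e_i)=r(e_{i+1})$. Its range is $r(e_1)$, and the domain of a finite path is that of its last edge. Vertices are paths of length $0$.

\begin{definition}\label{def:graph}
A \emph{labelled graph} is a graph $E$ with a map $k\colon E^1\to\Z\setminus\{0\}$ and a distinguished vertex $*$, such that
\begin{enumerate}
\item every vertex other than $*$ is the domain of an edge with range $*$,
\item every vertex is the range of an infinite path which is not eventually periodic.
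\end{enumerate}
\end{definition}

Consider the topological graph with vertex space $E^0\times\T$ and edge space $E^1\times\T$, in which $(e,z)$ has range $(r(e),z)$ and domain $(d(e),z^{k(e)})$. After the substitution $z\mapsto z^{\sgn k(e)}$, this is Katsura's $E\times_{n,m}\T$ with $n=|k|$ and $m=\sgn k$. We write $\cO_E$ for its $C^*$-algebra, and $p_v\in\cO_E$ for the unit of $C(\{v\}\times\T)$.

Let $E^0_{\rm rg}$ be the set of vertices which receive finitely many edges. Write $\Z^{(J)}$ for the free abelian group with basis $(\delta_j)_{j\in J}$. Define $N,M\colon\Z^{(E^0_{\rm rg})}\to\Z^{(E^0)}$ by
\[
N\delta_w=\sum_{r(e)=w}|k(e)|\,\delta_{d(e)},\qquad
M\delta_w=\sum_{r(e)=w}\sgn k(e)\,\delta_{d(e)},
\]
and let $1$ denote the inclusion map.

\begin{proposition}[{Katsura \cite[Propositions 1.4 and 5.7]{Ka4}}]\label{prop:Kat}
Suppose that $N-1$ and $M-1$ are injective. Then $K_0(\cO_E)\cong\coker(N-1)$, with $[p_v]$ corresponding to $\delta_v$, and $K_1(\cO_E)\cong\coker(M-1)$.
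\end{proposition}

Let $\Sigma$ be the boundary path space of $E$. It consists of the infinite paths and the finite paths with domain outside $E^0_{\rm rg}$. Its topology is generated by the cylinders $\mu\Sigma$ and their complements, and the cylinders are compact. The formula
\[
\sigma(e\omega,z)=(\omega,z^{k(e)})
\]
defines a local homeomorphism from an open subset of $\Sigma\times\T$ into $\Sigma\times\T$. Let
\[
\widetilde\cG=\{(x,p-q,y)\mid\sigma^p(x)=\sigma^q(y)\}
\]
be its Deaconu--Renault groupoid \cite{Re}, with the cocycle $c(x,n,y)=n$. It is covered by the compact open sets
\[
B(\mu,\nu)=\big\{\big((\mu\omega,z),|\mu|-|\nu|,(\nu\omega,z')\big)\ \big|\ \omega\in d(\mu)\Sigma,\ z^{k(\mu)}=z'^{\,k(\nu)}\big\},
\]
where $d(\mu)=d(\nu)$, and $k(\mu)$ is the product of the labels along $\mu$.

\begin{definition}
Let $\cG_E$ be the restriction of $\widetilde\cG$ to the compact open set $L={*}\Sigma\times\T$.
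\end{definition}

Every non-empty open subset of $\Sigma$ contains a cylinder. By Definition \ref{def:graph} (ii), it then contains an infinite path $\omega$ which is not eventually periodic. The points $(\omega,z)$ are free. So $\cG_E$ satisfies the hypothesis of Theorem A.

The following lemma is an instance of the groupoid description of topological graph algebras \cite{Ye,KaS}. We recall the argument because our graphs may be uncountable.

\begin{lemma}\label{lem:Cstar}
We have $\bK(C^*_r(\cG_E))\cong(K_0(\cO_E),[p_*],K_1(\cO_E))$.
\end{lemma}

\begin{proof}
For $f\in C_0(E^0\times\T)$, let $t^0(f)$ be the function $(\omega,z)\mapsto f(r(\omega),z)$ on the unit space of $\widetilde\cG$. For $\xi\in C_c(E^1\times\T)$, let $t^1(\xi)$ take the value $\xi(e,z)$ at $((e\omega,z),1,\sigma(e\omega,z))$ and vanish elsewhere. These maps satisfy the defining relations of $\cO_E$ \cite[Definition 1.3]{Ka4}. The map $t^0$ is injective, and $c$ provides a gauge action on $C_r^*(\widetilde\cG)$. By the gauge-invariant uniqueness theorem \cite[Theorem 4.5]{Ka1}, we obtain an embedding $\cO_E\to C^*_r(\widetilde\cG)$.

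For a finite path $\mu$ and $u\in C(\T)$, the image contains the function $s_{\mu,u}$ which equals $u(z)$ on $B(\mu,d(\mu))$ and vanishes elsewhere. Summing $s_{\mu,u}s_{\mu,u}^*$ over a fine partition of unity $\sum|u|^2=1$ gives $1_{\mu\Sigma\times\T}$. By the Stone--Weierstrass theorem, the products $s_{\mu,u}1_{\lambda\Sigma\times\T}s_{\nu,u'}^*$ span a dense subspace of $C(B(\mu,\nu))$. So the embedding is onto.

It identifies $p_*\cO_Ep_*$ with $C^*_r(\cG_E)$. This corner is full by Definition \ref{def:graph} (i), and the inclusion of a full corner is an isomorphism on $K$-theory.
\end{proof}

To pass from $C^*_r(\cG_E)$ to $\cA(\cG_E)$ we use a form of Takai duality. Let $A$ be a unital Banach algebra with a strongly continuous isometric action $\theta$ of $\T$, and let $A_n$ be its spectral subspaces. Let $\widehat A$ be the Banach algebra of matrices $(a_{ij})_{i,j\in\Z}$ with $a_{ij}\in A_{i-j}$ and norm $\sum\|a_{ij}\|<\infty$.

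\begin{lemma}\label{lem:Takai}
Let $A\to A'$ be a contractive unital equivariant homomorphism of such algebras. If $K_*(\widehat A)\to K_*(\widehat{A'})$ is an isomorphism, then so is $K_*(A)\to K_*(A')$.
\end{lemma}

\begin{proof}
Let $A^w\subset A$ be the Banach algebra of sums $\sum a_n$ with $a_n\in A_n$ and norm $\sum\|a_n\|<\infty$. It is dense in $A$. The theorem of Bochner and Phillips \cite{BP} says that if a pointwise invertible function from $\T$ to a Banach algebra has an absolutely convergent Fourier series, then so does its inverse. Applied to $z\mapsto\theta_z(a)$, it shows that Proposition \ref{prop:K} (ii) applies to $A^w\subset A$.

Let $\Z$ act on $\widehat A$ by $ae_{ij}\mapsto ae_{i+1,j+1}$, and let $u$ be the implementing element of the crossed product. The formula $ae_{ij}u^n\mapsto ae_{i,j-n}$ defines an isometric isomorphism of $\ell^1(\Z,\widehat A)$ onto the algebra of absolutely summable $\Z\times\Z$ matrices over $A^w$. By Proposition \ref{prop:K} (i), we obtain natural isomorphisms
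\[
K_*(\ell^1(\Z,\widehat A))\cong K_*(A^w)\cong K_*(A).
\]
Now apply Proposition \ref{prop:K} (iii).
\end{proof}

\begin{proposition}\label{prop:KA}
If $N-1$ and $M-1$ are injective, then
\[
\bK(\cA(\cG_E))\cong\big(\coker(N-1),\ [\delta_*],\ \coker(M-1)\big).
\]
\end{proposition}

\begin{proof}
Let $\cA_I$ be the completion of $C_c(\cG_E)$ in the norm $\|f\|_I=\max(\|f\|_r,\|f^*\|_r)$. It maps contractively and unitally to both $\cA(\cG_E)$ and $C^*_r(\cG_E)$. By Proposition \ref{prop:Kat} and Lemma \ref{lem:Cstar}, it suffices to show that both maps are isomorphisms on $K$-theory.

Let $A$ be any of the three completions. Its norm lies between $\|\cdot\|_\infty$ and $\|\cdot\|_I$, and $\theta_z(f)=z^cf$ defines an isometric circle action on it. The algebra $\widehat A$ is a completion of $C_c(\cH)$, where
\[
\cH=\{(i,\gamma,j)\in\Z\times\cG_E\times\Z\mid c(\gamma)=i-j\}.
\]
For a finite set $F\subset E^1$ and $p\in\N$, let $\cH_{F,p}$ consist of the $(i,\gamma,j)$ with $|i|,|j|\le p$ such that $\gamma\in B(\mu,\nu)$ for some paths $\mu,\nu$ with range $*$ and edges in $F$ satisfying
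\[
|\mu|-i=|\nu|-j\le p .
\]
These sets are compact and open, and they form a directed family covering $\cH$.

They are also closed under multiplication. Indeed, let $(i,\gamma,j)$ and $(j,\gamma',l)$ be composable elements, with witnesses $(\mu,\nu)$ and $(\mu',\nu')$. One of $\nu,\mu'$ extends the other. If $\mu'=\nu\lambda$, then $(\mu\lambda,\nu')$ is a witness for the product. The other case is symmetric.

On the subalgebra $C(\cH_{F,p})$, the norm of $\widehat A$ is equivalent to the supremum norm, by compactness. Hence Proposition \ref{prop:K} (i) gives
\[
K_*(\widehat A)=\varinjlim K_*\big(C(\cH_{F,p})\big)
\]
for each of the three choices of $A$, compatibly with the maps between them. Lemma \ref{lem:Takai} finishes the proof.
\end{proof}

\section{Construction of all $K$-groups}\label{sec:all}

It remains to choose the labels. The next lemma adapts the block matrices of \cite[Lemmas 6.4 and 6.10]{Ka4}, which Katsura credits in turn to an idea of Szyma\'nski \cite{Sz}. A large positive matrix is added to make all multiplicities admissible, and then cancels in the cokernel.

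\begin{lemma}\label{lem:matrix}
For abelian groups $G_0,G_1$ and $g\in G_0$, there is a labelled graph $E$ such that $N-1$ and $M-1$ are injective and
\[
\big(\coker(N-1),[\delta_*],\coker(M-1)\big)\cong(G_0,g,G_1).
\]
If $G_0$ and $G_1$ are countable, then $E$ can be chosen countable.
\end{lemma}

\begin{proof}
Let $J$ be a set of cardinality $\max(\aleph_0,|G_0|,|G_1|)$, and put $J_*=J\sqcup\{*\}$. Choose surjections from $\Z^{(J_*)}$ onto $G_0$ and $G_1$, each of which kills $|J|$ basis vectors, such that the first sends $\delta_*$ to $g$. Their kernels are free of rank $|J|$. So they are the images of injective maps $T,S\colon\Z^{(J)}\to\Z^{(J_*)}$, respectively. Define $R\colon\Z^{(J)}\to\Z^{(J_*)}$ by
\[
R_{vj}=\begin{cases}|T_{vj}|+|S_{vj}|+2&\text{if }(T_{vj},S_{vj})\ne(0,0),\\0&\text{otherwise.}\end{cases}
\]

For integers $a\ge|b|+2$, an \emph{$(a,b)$-bundle} is a family of parallel edges consisting of $|b|$ edges labelled $\sgn b$, one edge labelled $-1$, and one edge labelled $a-|b|-1$. The absolute values of its labels add up to $a$, and their signs add up to $b$.

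Let $E^0=J_*\sqcup J'$, where $J'=\{j'\mid j\in J\}$ is a copy of $J$. Whenever $R_{vj}\ne0$, draw an $(R_{vj}+T_{vj},S_{vj})$-bundle from $v$ to $j$, and an $(R_{vj},0)$-bundle from $v$ to $j'$. Then add the following edges, all labelled $1$:
\begin{itemize}
\item for each $j\in J$, one loop at $j$, two loops at $j'$, and one edge from $j'$ to $j$;
\item one edge from each vertex other than $*$ to $*$.
\end{itemize}
The result is a labelled graph with $E^0_{\rm rg}=J\sqcup J'$. We have
\begin{align*}
(N-1)\delta_{j'}&=\delta_{j'}+R\delta_j,&(N-1)(\delta_j-\delta_{j'})&=T\delta_j,\\
(M-1)\delta_{j'}&=\delta_{j'},&(M-1)(\delta_j-\delta_{j'})&=S\delta_j.
\end{align*}
The vectors $\delta_{j'}+R\delta_j$ form a basis of a complement of $\Z^{(J_*)}$ in $\Z^{(E^0)}$, and so do the vectors $\delta_{j'}$. Hence $N-1$ and $M-1$ are injective, and the inclusion of $\Z^{(J_*)}$ identifies their cokernels with $\coker T\cong G_0$ and $\coker S\cong G_1$.
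\end{proof}

\begin{proof}[Proof of Theorem B]
Take $E$ from Lemma \ref{lem:matrix}, and apply Theorem A to $\cG_E$. The six-term exact sequence gives $\bK(\cB(C(K)))\cong\bK(\cA(\cG_E))$. By Proposition \ref{prop:KA}, this is $(G_0,g,G_1)$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $E$ have the single vertex $*$ and $q+1$ loops labelled $1$. Apply Theorem A to $\cG_E$. By Proposition \ref{prop:KA}, the class $[1]$ has order $q$ in $K_0(\cB(C(K)))$. So $C(K)^m\cong C(K)^n$ implies $m\equiv n\pmod q$.

Conversely, the functions $s_e=1_{B(e,*)}$ and $t_e=1_{B(*,e)}$ satisfy $t_es_{e'}=\delta_{e,e'}$ and $\sum_es_et_e=1$. Their images under the unital splitting give $C(K)\cong C(K)^{q+1}$.
\end{proof}

\section{Separable spaces}\label{sec:sep}

In this section we prove Theorem D. The transfinite step functions of Section \ref{sec:step} are replaced by sequences of controlled variation.

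Fix a separable unital Banach algebra $A$, and a countable dense subring $A_0$ containing $1$. Consider the left module $H=A\oplus A$ with the maximum norm, and its closed submodules
\[
\{0\},\qquad 0\oplus A,\qquad\{(x,xb)\mid x\in A\}\quad(b\in A_0).
\]
List them as $H_1=\{0\},H_2,H_3,\dots$, with each occurring infinitely often. The set $A_0\oplus A_0$ meets each $H_l$ in a dense subset.

An operator which preserves every $H_l$ has the form $T_1\oplus T_2$, with $T_2(xb)=T_1(x)b$ for all $x\in A$ and $b\in A_0$. It is therefore left multiplication by $T_1(1)$. So we may identify $A$ with the algebra of operators on $H$ which preserve every $H_l$.

Put $q_l(h)=\operatorname{dist}(h,H_l)$ and $m_l=(l!)^2$. For a sequence $x=(x_n)_{n\ge1}$ in $H$, with the convention $x_0=0$, define
\[
v_l(x)=\sup_{0\le p_0\le\dots\le p_{m_l}}\ \sum_{i=1}^{m_l}q_l(x_{p_i}-x_{p_{i-1}}),\qquad
\|x\|=\Big(\sum_{l\ge1}\frac{v_l(x)^2}{(l!)^2}\Big)^{1/2}.
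\]
We have
\begin{equation}\label{eq:est}
\sup_n\|x_n\|\le\|x\|,\qquad v_l(x)\le2m_l\sup_n\|x_n\|,\qquad\|1_{[n,\infty)}h\|\le2\|h\|.
\end{equation}
A \emph{resampling} of $x$ is a sequence $x\circ\theta$, where $\theta$ is non-decreasing and $\theta(0)=0$. Resampling does not increase any $v_l$. In particular this applies to the tails $1_{(n,\infty)}x$.

For a sequence $\bF=(F_n)$ of finite-dimensional subspaces of $H$, let $\widetilde J(\bF)$ be the Banach space of sequences with $x_n\in F_n$ and $\|x\|<\infty$. Let $J(\bF)$ be the closed subspace of those with $x_n\to0$.

\begin{lemma}\label{lem:bidual}
Every sequence in $\widetilde J(\bF)$ converges in $H$. The space $J(\bF)$ is separable, and its bidual is $\widetilde J(\bF)$ with an equivalent norm. On bounded sets, weak$^*$ convergence is coordinatewise convergence.
\end{lemma}

\begin{proof}
If $x$ is not Cauchy, there is $\e>0$ such that $v_l(x)\ge\e\lfloor m_l/2\rfloor$ whenever $H_l=\{0\}$. Then $\|x\|=\infty$.

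If $x\in J(\bF)$, then for each $l$ the quantity $v_l(1_{(n,\infty)}x)$ is at most $v_l(x)$, and tends to $0$ by \eqref{eq:est}. By dominated convergence the tails of $x$ tend to $0$ in norm. So the $F_n$ form a finite-dimensional decomposition of $J(\bF)$.

We show that it is shrinking. Otherwise there are a functional $x^*$ and a bounded block sequence $(x^k)$ with $x^*(x^k)\ge1$. Passing to averages, we may assume that $\sup_n\|x^k_n\|\to0$. By \eqref{eq:est}, the vectors $\xi^k=(v_l(x^k)/l!)_l$ tend weakly to $0$ in $\ell_2$. By Mazur's theorem, they have convex combinations of arbitrarily small norm. This contradicts
\[
1\le\|x^*\|\,\Big\|\sum t_kx^k\Big\|\le\|x^*\|\,\Big\|\sum t_k\xi^k\Big\|_2 .
\]

The bidual of a space with a shrinking decomposition consists of the sequences whose partial sums are bounded, see \cite[Sections 1.b and 1.g]{LT}. Here these are exactly the elements of $\widetilde J(\bF)$.
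\end{proof}

Choose finite-dimensional subspaces $V_n\subset A$ with $1\in V_1$ and $V_nV_n\subset V_{n+1}$, whose union contains $A_0$. Put $F_n=V_n\oplus V_n$ and $X=J(\bF)$. The limit map $X^{**}\to H$ has kernel $X$. It is onto, because every $h\in H$ is an absolutely convergent sum of vectors $h_k\in F_{n_k}$, and $\sum_k1_{[n_k,\infty)}h_k$ has limit $h$. So $X^{**}/X\cong H$, and $X^{**}$ is separable.

For $T\in\cB(X)$, let $\phi(T)$ be the operator induced by $T^{**}$ on $H$. Then $\phi$ is a continuous unital homomorphism with kernel $\cW(X)$.

\begin{lemma}\label{lem:range}
The range of $\phi$ is $A$.
\end{lemma}

\begin{proof}
Let $a\in V_N$. Put $(T_ax)_n=ax_{n-1}$ for $n>N$, and $(T_ax)_n=0$ otherwise. Since $q_l(ah)\le\|a\|q_l(h)$, this defines an operator on $X$ with $\|T_a\|\le\|a\|$ and $\phi(T_a)=a$. Every element of $A$ is an absolutely convergent sum of such elements $a$. So the range contains $A$.

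Conversely, let $T\in\cB(X)$. Take one of the submodules $H'$ in our list, a vector $h\in H'\cap(A_0\oplus A_0)$, and put $h'=\phi(T)h$. It suffices to show that $h'\in H'$.

For large $n$, the sequences $s^n=1_{[n,\infty)}h$ lie in $X^{**}$, and they tend weak$^*$ to $0$. So $y^n=T^{**}s^n$ tends to $0$ coordinatewise, while each $y^n$ is a sequence with limit $h'$. Fix $l\ge2$ with $H_l=H'$, and put $m=m_l$. Given $\eta>0$, we can choose alternately $n_1<\dots<n_m$ and $0=p_0<p_1<\dots<p_m$ so that
\[
\|y^{n_k}_{p_i}\|<\eta\quad(i<k),\qquad\|y^{n_k}_{p_i}-h'\|<\eta\quad(i\ge k).
\]
Put $s=\sum_{k=1}^m(-1)^ks^{n_k}$. The increment of $T^{**}s$ from $p_{i-1}$ to $p_i$ is within $2m\eta$ of $(-1)^ih'$. For small $\eta$ this gives $v_l(T^{**}s)\ge m\,q_l(h')-1$, and hence
\[
\|T^{**}s\|\ge l!\,\operatorname{dist}(h',H')-1 .
\]
On the other hand, $s$ takes only the values $0$ and $-h$, and has $m$ jumps. So $v_l(s)=0$, and $v_j(s)\le\min(m_j,m_l)\|h\|$ for all $j$. Therefore
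\[
\|s\|^2\le\|h\|^2\Big(\sum_{j<l}(j!)^2+(l!)^4\sum_{j>l}(j!)^{-2}\Big)\le4\big((l-1)!\big)^2\|h\|^2 .
\]
Since $T^{**}$ is bounded and $l$ can be arbitrarily large, $\operatorname{dist}(h',H')=0$.
\end{proof}

Let $\bF'$ be the concatenation of the blocks $(F_1,\dots,F_N,\{0\})$ for $N=1,2,\dots$, and put $Z_0=J(\bF')$. Every element of $\widetilde J(\bF')$ converges and has infinitely many zero entries. By Lemma \ref{lem:bidual}, $Z_0$ is reflexive. Put $Z=\ell_2(Z_0)$.

\begin{lemma}\label{lem:factor}
The operators on $X$ which factor through $Z$ are dense in $\cW(X)$.
\end{lemma}

\begin{proof}
Such operators are weakly compact, since $Z$ is reflexive.

For an infinite set $\Gamma=\{c_1<c_2<\cdots\}$ of positive integers, let $X_\Gamma$ be the space of $x\in X$ which vanish on $\Gamma$. We claim that the inclusion $X_\Gamma\to X$ factors through $Z_0$. Put $c_0=0$. For $c_{k-1}<n\le c_k$, let $\theta(n)$ be the position in $\bF'$ of the entry $F_n$ of block number $c_k$. Then $z\mapsto z\circ\theta$ is a contraction $Z_0\to X$. For $x\in X_\Gamma$, place $x_n$ at position $\theta(n)$ and put zeros elsewhere. The result is a resampling of $x$, because every inserted string of zeros follows one of the entries $x_{c_k}=0$. So this is a contraction $X_\Gamma\to Z_0$, and the claim follows.

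Now let $T\in\cW(X)$ and $\e>0$. Define finite rank operators $R_n\colon X\to H$ by $R_nx=(Tx)_n$. The functions $(x^{**},h^*)\mapsto h^*(R_n^{**}x^{**})$ are continuous and uniformly bounded on the product of the weak$^*$ compact unit balls. They tend pointwise to $0$, because $\phi(T)=0$, and hence they tend weakly to $0$. By Mazur's theorem, there are consecutive intervals $I_1<I_2<\cdots$ covering the positive integers, and convex combinations
\[
u_k(x)=\sum_{p\in I_k}t_px_p\qquad\text{with}\qquad\|u_k\circ T\|<2^{-k}\e .
\]

For $i\in\{0,1\}$, define $S_ix$ to be $x_n-u_k(x)$ at $n\in I_{k+1}$ whenever $k\ge1$ and $k\equiv i\pmod2$, and to be zero elsewhere. Suppose first that each $u_k$ is the evaluation at a single point $p_k\in I_k$. Then $S_ix$ is a difference of two resamplings of $x$. Namely, for $k\equiv i$, both sample $x_{p_k}$ on $I_k$, while on $I_{k+1}$ they sample $x_n$ and $x_{p_k}$, respectively. (If $i=0$, both sample $x_0$ on $I_1$.) So $v_l(S_ix)\le2v_l(x)$. By convexity this inequality holds for general $u_k$.

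Thus $S_0$, $S_1$ and $x\mapsto1_{I_1}x$ are operators on $X$, each with range in some $X_\Gamma$. Their sum $S$ factors through $Z$. Finally,
\[
(T-ST)x=\sum_{k\ge1}1_{I_{k+1}}u_k(Tx),
\]
so $\|T-ST\|\le4\e$ by \eqref{eq:est}.
\end{proof}

\begin{proof}[Proof of Theorem D]
Put $Y=X\oplus Z$. Since $Z$ is separable and reflexive, $Y^{**}$ is separable and
\[
\cB(Y)/\cW(Y)\cong\cB(X)/\cW(X)\cong A
\]
by Lemma \ref{lem:range}. By Lemma \ref{lem:factor}, $\cW(Y)$ is the closure of the ideal of operators which factor through $Z$. Lemma \ref{lem:ideal} and the six-term exact sequence give $\bK(\cB(Y))\cong\bK(A)$.

For the last assertion, take a countable graph $E$ from Lemma \ref{lem:matrix} and put $A=\cA(\cG_E)$. This algebra is separable, and $\bK(A)\cong(G_0,g,G_1)$ by Proposition \ref{prop:KA}.
\end{proof}

\end{document}
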